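\documentclass[11pt,a4paper]{article}
\usepackage{times}
\usepackage{a4wide}
\usepackage[british]{babel}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sit}[thm]{Situation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Fbar}{\overline{\FF}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
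\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\length}{length}

\title{Galois representations of weight one\\ ramified at a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study odd two-dimensional mod~$p$ Galois representations which are
unramified at~$p$ and have large image. The main result is that for
infinitely many primes~$p$ there is such a representation which is
unramified outside~$31$. Thus, for infinitely many~$p$, some
$\PSL_2(\FF_{p^r})$ or $\PGL_2(\FF_{p^r})$ is the Galois group over~$\QQ$
of a number field whose discriminant is, up to sign, a power of~$31$.
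\end{abstract}

\section{Introduction}

Let $\rho:\Gal(\Qbar/\QQ)\to\GL_2(\Fbar_p)$ be continuous, odd and
irreducible. Following Wiese~\cite{Wie07}, we say that $\rho$ has
\emph{weight one} when $p$ does not ramify in it. The irreducible
representations attached to Katz eigenforms of weight~$1$ over~$\Fbar_p$
have this property (\cite{CV}, \cite{Wie14}). These representations are
responsible for a failure of multiplicity one in modular Jacobians. Wiese
showed that multiplicity one fails for them if the Frobenius at~$p$ is scalar,
and for odd~$p$ and minimal level Calegari and Geraghty~\cite{CG} showed that
the multiplicity is then~$2$.

Much less is known about which representations of weight one exist. The
evident ones are the reductions of Artin representations. By Dickson's theorem,
a projective image which is not dihedral, $A_4$, $S_4$ or~$A_5$ is of the form
$\PSL_2(\FF_{p^r})$ or $\PGL_2(\FF_{p^r})$, and we then call the image
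\emph{large}. A representation of weight one with large image realises a group
of Lie type in characteristic~$p$ without ramification at~$p$. A fixed newform
of weight at least~$2$ can do this for only finitely many~$p$. Such
representations belong to torsion classes in the coherent cohomology of modular
curves, and no dimension formula predicts them.

We prove here that representations of weight one with large image exist in
infinitely many characteristics even if the ramification is confined to one
fixed prime. More precisely, for every $n\ge 3$ there are a prime~$p$ with
$p^{30}\equiv 1 \bmod 31^{n-1}$ and a mod~$p$ representation of weight one,
conductor~$31^{2n}$ and large image (Theorem~\ref{mainthm}). Hence the Galois
group of the maximal extension of~$\QQ$ unramified outside $31$ and~$\infty$ has
a quotient $\PSL_2(\FF_{p^r})$ or $\PGL_2(\FF_{p^r})$ for infinitely many~$p$.
We know of no earlier proof of this with any finite set of primes in place
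of~$\{31\}$.

The first examples with large image were found by computation: by Mestre for
$p=2$ (see~\cite{Edi06}) and by Buzzard~\cite{Buz} for $p=199$.
Schaeffer~\cite{Sch} found many more, among them a
$\PGL_2(\FF_{74873})$-extension ramified only at~$7$, and his data suggest that
the torsion grows rapidly with the level. Arias-de-Reyna, Legrand and
Wiese~\cite{ALW} constructed infinite families for $p\in\{3,5,7,11\}$, in which
the set of ramified primes varies. Calegari~\cite{Cal} proved that for every~$p$
some Katz form of weight~$1$ fails to lift to characteristic zero in its level.
His argument avoids representations with large image, whose construction he
points out to be difficult.

\subsection*{Overview}

We show that a certain torsion module is non-zero by computing its ideal class.
In Section~\ref{theta} theta functions are used to construct a vector
bundle~$\cV$ on the modular curve of level one over a cyclotomic ring~$B$.
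Away from~$31$ its sections are forms of weight~$1$ with a fixed, wildly
ramified, cuspidal type at~$31$ (Proposition~\ref{propV}). The construction also
gives control at the supersingular points in characteristic~$31$. In
Section~\ref{compare} sections of~$\cV$ in characteristic~$31$ are turned into
cusp forms of level one and small weight. It follows that $H^1(\cV)$ is finite
of order prime to~$31$ (Corollary~\ref{finite}). In Section~\ref{class} a fixed
point argument computes the image of the class of $H^1(\cV)$ under a character
$\varphi:\Pic(B)\to\FF_{31}$, and the result is not zero
(Theorem~\ref{thmclass}). The character is constructed in Appendix~\ref{app}.
It kills the primes above any $p\neq 31$ with $p^{30}\not\equiv 1 \bmod 31^{n-1}$.
In Section~\ref{conclude} we deduce the main theorem and its corollaries.

Several of the ingredients have a history. The construction of representations
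of $\SL_2(\ZZ/N)$ from binary theta functions goes back to
Kloosterman~\cite{Klo}. Chinburg, Pappas and Taylor~\cite{CPT} expressed the
ideal classes of lattices of weight~$2$ forms of prime level through a second
Stickelberger element, and Theorem~\ref{thmclass} is a wildly ramified analogue
of one component of their formula. The fixed point argument is that of
Thomason~\cite{Tho}. The classes of split primes in cyclotomic towers over real
quadratic fields are familiar from work on Greenberg's conjecture
(\cite{Gre},~\cite{FK}).

\subsection*{Notations}

Throughout, $\ell=31$. We put $e(x)=\exp(2\pi i x)$ and $q=e(\tau)$. For odd~$M$
and $x\in\ZZ/M=\ZZ[1/2]/M$ we put $e_M(x)=e(x'/M)$, where $x'$ is an integer
representing~$x$. The character $j\mapsto\left(\frac{2}{j}\right)$ of
conductor~$8$ is called~$\psi$.

Let $\Lambda=\ZZ[i]$, with $|v|^2=v\bar v$ and
$\langle v,w\rangle=\mathrm{Re}(v\bar w)$. The ring $k=\Lambda/\ell$ is a field
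with $\ell^2$ elements. The units of $\Lambda/\ell^n$ are called
\emph{primitive}.

Let $X^\circ$ be the moduli stack of elliptic curves over $\ZZ[1/6]$, with
compactification~$X$, universal curve~$E$ and Hodge bundle~$\omega$. Let
$Y^\circ$ be the stack of Drinfeld bases $\Lambda/\ell\to E[\ell]$ and let
$\pi:Y\to X$ be the normalisation of $X$ in~$Y^\circ$. The map~$\pi$ is finite
and flat, and $Y$ is regular of dimension two (\cite{KM}, Theorems~5.1.1
and~10.9.1). Since $6$ is inverted, all our stacks are tame.

\subsection*{Situation}

The following data are fixed in Sections~\ref{theta} to~\ref{class} and in the
appendix.

\begin{sit}\label{sit}
Let $n\ge 3$ and $N=\ell^n$.
\begin{enumerate}[(I)]
\item The group $T=\{\gamma\in\Lambda/N : |\gamma|^2=1\}$ is cyclic. Write
$T=\mu\times\Gamma$ with $\mu$ of order~$32$ and $\Gamma$ of order~$N/\ell$. We
identify $\mu$ with its image in~$k^\times$. The element
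$\gamma_0=1+iN/\ell$ of~$\Gamma$ has order~$\ell$. The group~$T$ acts freely on
the primitive elements of $\Lambda/N$, and the orbits are the fibres of the
surjection $v\mapsto -|v|^2/2$ onto $(\ZZ/N)^\times$. Choose an element~$v_b$
above each $b\in(\ZZ/N)^\times$.

\item Let $B_0=\ZZ[1/6,\zeta_{32}]$ and $B=B_0\otimes\ZZ[\zeta_{N/\ell}]$. Choose
an injective character $\chi:T\to B^\times$ and put $\xi=\chi|_\mu$. For
$j\in(\ZZ/32)^\times$ let $\sigma_j$ be the automorphism of~$B$ which raises
$\zeta_{32}$ to the $j$-th power and fixes~$\zeta_{N/\ell}$. Let $\fL$ be the
prime of~$B$ above~$\ell$ for which $\xi \bmod \fL$ is the inclusion
$\mu\subset k^\times$ under some isomorphism $B/\fL\cong k$. The primes
above~$\ell$ are the eight ideals $\fL_j=\sigma_j\fL$ with
$j\in(\ZZ/32)^\times/\pm1$.
\end{enumerate}
\end{sit}

\section{Theta functions, torsion points and modular curves}\label{theta}

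The stack $X^\circ$ is smooth over $\ZZ[1/6]$ with geometrically connected
fibres, so the $q$-expansion principle holds for every vector bundle on it. A
section over~$\CC$ whose value on the Tate curve has coefficients in $\ZZ[1/6]$
is defined over $\ZZ[1/6]$, and a section over a field is determined by its value
on the Tate curve. Moreover, a morphism of vector bundles which is invertible
over~$\CC$ and on the Tate curve over $\ZZ[1/6]((q))$ is invertible, because its
determinant has no zero in codimension one.

Let $A=E\otimes\Lambda=E\times E$, with structure map $\mathrm{pr}:A\to X^\circ$,
and let $D$ be the divisor $0\times E+E\times 0$. For $M=\ell^m$ with $m\ge 0$
put
$$\cW_M=\omega^{1-M}\otimes \mathrm{pr}_*\cO(MD).$$
This is a vector bundle of rank~$M^2$ on~$X^\circ$. For $c\in\ZZ/M$ let
$$\theta_{M,c}(\tau,z)=\sum_{r\in\frac12+\ZZ,\ r\equiv c \bmod M}
(-1)^{r-1/2}\,e\Big(\frac{r^2\tau}{2M}+rz\Big),$$
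and let $\vartheta=\theta_{1,0}$ be the odd Jacobi theta function. For
$z=(z_1,z_2)$ and $v=v_1+iv_2\in\Lambda/M$ we put
$$\Theta(z)=\vartheta(\tau,z_1)\,\vartheta(\tau,z_2),\qquad
u_v(\tau,z)=\frac{\theta_{M,v_1}(\tau,z_1)\,\theta_{M,v_2}(\tau,z_2)}{\Theta(z)^M}.$$
We begin by recording some classical facts in this normalisation.

\begin{prop}\label{classical}
\begin{enumerate}[(a)]
\item The $u_v$ form a basis of $\cW_M$ over the upper half plane, and
\begin{equation}\label{weil}
\begin{split}
u_v(\tau+1,z)&=e_M(|v|^2/2)\,u_v(\tau,z),\\
\tau^{M-1}u_v(-1/\tau,z/\tau)&=\frac{(-1)^m}{M}\sum_{w\in\Lambda/M}
e_M(-\langle v,w\rangle)\,u_w(\tau,z).
\end{split}
\end{equation}
The resulting action of $\SL_2(\ZZ)$ on $\bigoplus_v\CC u_v$ is trivial
on~$\Gamma(M)$.
\item The sections of $\cW_M$ on the Tate curve over $\ZZ[1/6]((q))$ are the sums
$\sum_v f_vu_v$ with $f_v\in q^{b/M}\ZZ[1/6]((q))$, where
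$b\equiv -|v|^2/2 \bmod M$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The $M$ functions $\theta_{M,c}$ are linearly independent and have the same
factors of automorphy in~$z$ as~$\vartheta^M$. This gives the first claim.
Under $\tau\mapsto\tau+1$ the function $\theta_{M,c}$ is multiplied by
$e(M/8)\,e_M(c^2/2)$. Poisson summation gives
$$\theta_{M,c}(-1/\tau,z/\tau)=\pm i\,(\tau/iM)^{1/2}\,e(Mz^2/2\tau)
\sum_{c'}e_M(-cc')\,\theta_{M,c'}(\tau,z),$$
with a sign depending only on~$M$. As $i^{M-1}=(-1)^m$, we obtain~\eqref{weil}.
These are the formulae of the Weil representation of the quadratic module
$(\Lambda/M,|v|^2/2)$, which factors through $\SL_2(\ZZ/M)$ (see~\cite{Nob}).

(b) It suffices to treat one factor~$E$. Let $u$ be one of the $M$ monomials in
the Weierstrass coordinates which form a basis of $H^0(E,\cO(M\cdot 0))$. The
Fourier series of $u\vartheta^M$ has coefficients in $\ZZ[1/6]$, so
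$u\vartheta^M=\sum_c f_c\,\theta_{M,c}$ with series~$f_c$ over $\ZZ[1/6]$. Their
exponents are dictated by the behaviour under $\tau\mapsto\tau+1$. Consider the
determinant of the resulting $M\times M$ matrix. By~(a), a power of it is a
modular form of level one without zeros on the upper half plane. It is therefore
a constant times a rational power of~$\Delta$. The expansions of the monomials
stay linearly independent over $\FF_p((q))$ for all $p\ge5$, so the constant is a
unit.
\end{proof}

We write $\cW=\cW_N$ and fix $\delta\in\Lambda/N$ with $|\delta|^2=-1$.

\begin{lem}\label{maps}
The following formulae define morphisms of vector bundles on~$X^\circ$:
\begin{enumerate}[(a)]
\item an action of $T$ on $\cW_M$ for $M\mid N$, by $\gamma u_v=u_{\gamma v}$;
\item a $T$-invariant perfect pairing $\cW\otimes\cW\to\cO$, by $(u_v,u_w)=1$ if
$w=\delta v$ and $(u_v,u_w)=0$ otherwise;
\item a $T$-equivariant map $\kappa:\cW\to\cW_{N/\ell^2}$, by
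$\kappa(u_{\ell v})=u_v$ and $\kappa(u_v)=0$ for primitive~$v$.
\end{enumerate}
\end{lem}

\begin{proof}
By orthogonality of characters, each formula is compatible with the two
transformations~\eqref{weil}. So it defines a morphism over~$\CC$. Now apply
Proposition~\ref{classical}~(b) and the $q$-expansion principle.
\end{proof}

Let $Z=\Hom(\Lambda/\ell,E[\ell])$. The Weil pairing makes $Z$ the Cartier dual
of~$A[\ell]$, so a representation of $A[\ell]$ is the same as an
$\cO_Z$-module. The $\ell$-division polynomial identifies $\cO(ND)$ with
$[\ell]^*\cO((N/\ell^2)D)$, up to a power of~$\omega$. Hence $A[\ell]$ acts
on~$\cW$ by translation, and we may view $\cW$ as a sheaf on~$Z$.
Analytically, the identification replaces the denominator $\Theta(z)^N$
of~$u_v$ by $\Theta(\ell z)^{N/\ell^2}$, up to a factor independent of~$z$.
One reads off from the series that, for $y\in\Lambda$, the translations by
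$y/\ell$ and by $y\tau/\ell$ are
\begin{equation}\label{transl}
u_v\mapsto e_\ell(\langle v,y\rangle)\,u_v
\qquad\text{and}\qquad u_v\mapsto u_{v+yN/\ell}.
\end{equation}

\begin{prop}\label{free}
The sheaf $\cW$ is locally free of rank $N^2/\ell^4$ on~$Z$. The action of~$T$
on~$\cW$ covers its action on~$Z$ through~$\mu$. The map~$\kappa$ induces an
isomorphism from the restriction of~$\cW$ to the zero section of~$Z$
onto~$\cW_{N/\ell^2}$.
\end{prop}

\begin{proof}
Up to a power of~$\omega$, the bundle~$\cW$ is the direct image of
$\cO((N/\ell^2)D)\otimes[\ell]_*\cO_A$. Since $[\ell]$ is an $A[\ell]$-torsor,
$[\ell]_*\cO_A$ is, locally for the flat topology, the regular representation
of~$A[\ell]$. This is the linear dual of~$\cO_Z$, which is an invertible
$\cO_Z$-module because $Z$ is Gorenstein over~$X^\circ$. So $[\ell]_*\cO_A$
is a line bundle~$\mathcal P$ on $A\times_{X^\circ}Z$. Above a geometric point
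of~$Z$ it becomes trivial under~$[\ell]^*$, and hence is numerically trivial.
Therefore $\cO((N/\ell^2)D)\otimes\mathcal P$ has, on each fibre over~$Z$, a space
of sections of dimension $(N/\ell^2)^2$ and no higher cohomology (\cite{Mum},
\S16). This proves the first statement.

The second statement can be checked over~$\CC$, where it follows
from~\eqref{transl}. The same formulae show that $\kappa$ is invariant
under~$A[\ell]$. So $\kappa$ factors through the coinvariants, which are the
restriction of~$\cW$ to the zero section. We obtain a map between vector bundles
of the same rank. It is surjective over~$\CC$ and on the Tate curve, and thus an
isomorphism.
\end{proof}

The stack $Y^\circ$ is closed in~$Z$ and stable under~$\mu$. Let $\cL^\circ$ be
the restriction of~$\cW$ to~$Y^\circ$. It is a $T$-equivariant vector bundle,
and $\pi_*\cL^\circ$ is a quotient of~$\cW$.

\begin{lem}\label{quotient}
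Over~$\CC$, the bundle $\pi_*\cL^\circ$ is the sum of the eigenspaces
of~$\gamma_0$ on~$\cW$ with eigenvalue different from~$1$. In particular,
$1+\gamma_0+\dots+\gamma_0^{\ell-1}$ annihilates~$\cL^\circ$.
\end{lem}

\begin{proof}
The vectors $\sum_{y\in\Lambda/\ell}e_\ell(-\langle w,y\rangle)\,u_{v+yN/\ell}$,
for $v\in\Lambda/N$ and $w\in\Lambda/\ell$, span~$\cW$. By~\eqref{transl} they
are eigenvectors of~$A[\ell]$. In suitable coordinates on~$E[\ell]$ the
corresponding point of~$Z$ is
$y\mapsto(\langle v,y\rangle,\langle w,y\rangle)$. This is a basis if and only
if $\langle w,iv\rangle\ne0$ in~$\FF_\ell$. On the other hand, $\gamma_0$
multiplies the vector by $e_\ell(\langle w,iv\rangle)$.
\end{proof}

The eigenvectors in this proof have constant coefficients in the basis~$(u_v)$.
We may therefore extend $\cL^\circ_\CC$ to~$Y_\CC$ by asking that the
coefficients in this basis be bounded at the cusps. This is a condition on the
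exponents of $q$-expansions, so the extension is defined over~$\QQ$. Every point
of codimension one of~$Y$ lies in $Y^\circ$ or in~$Y_\QQ$. Hence there is a unique
reflexive coherent sheaf~$\cL$ on~$Y$ with the given restrictions to these two. It
is a vector bundle since $Y$ is regular of dimension two, and the action of~$T$
extends to it.

Put $\cF=\omega\otimes\cL\otimes B_0$. By Lemma~\ref{quotient}, the
action of~$\Gamma$ makes $\cF$ a sheaf of $B$-modules, with $\gamma\in\Gamma$
acting as~$\chi(\gamma)$. We define
$$\cV=\text{the $\xi$-eigenspace of $\mu$ in }\pi_*\cF .$$
Let $\Sigma_\chi$ be the representation
$\big(\bigoplus_v\ZZ[1/6\ell,\zeta_N]\,u_v\big)\otimes_{\ZZ[T],\chi}B$ of
$\SL_2(\ZZ/N)$. It has the basis $(u_{v_b})_b$. Let $X(N)$ be the geometrically
connected modular curve of level~$\Gamma(N)$ over $\ZZ[1/6\ell,\zeta_N]$.

\begin{prop}\label{propV}
\begin{enumerate}[(a)]
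\item The sheaf $\cV$ is a vector bundle on~$X_B$. Over~$X^\circ$ it is a
quotient of $\omega\otimes\cW\otimes B_0$.
\item On the Tate curve $\cV$ is $\bigoplus_{b\in(\ZZ/N)^\times}q^{b/N}B((q))$,
and the quotient map sends $\sum f_vu_v$ to the family
$$F_b=\sum_{\gamma\in T}\chi(\gamma)\,f_{\gamma v_b}.$$
For a section of~$\cV$ near the cusp, all exponents in the $F_b$ are positive.
\item The pullback of $\cV$ to the non-cuspidal part of~$X(N)$ is
$\omega\otimes\Sigma_\chi$, compatibly with $\SL_2(\ZZ/N)$, and the $F_b$ are the
coordinates in the basis~$(u_{v_b})$. For each embedding $B\to\CC$,
$$H^i(X,\cV)\otimes_B\CC=\big(H^i(X(N)_\CC,\omega)\otimes\Sigma_{\chi,\CC}\big)^{\SL_2(\ZZ/N)}.$$
\end{enumerate}
\end{prop}

\begin{proof}
(a) As $32$ is invertible, $\cV$ is a direct summand of~$\pi_*\cF$. This gives
the second claim and shows that $\cV$ is locally free over~$X$. So it is a
maximal Cohen--Macaulay sheaf on the regular stack~$X_B$, that is, a vector
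bundle.

(b) By Lemma~\ref{quotient} the surjection
$\omega\otimes\cW\otimes_{\ZZ[T],\chi}B\to\cV|_{X^\circ}$ is bijective in
characteristic zero. Its kernel is thus the $\ZZ$-torsion. An imprimitive~$u_v$
is fixed by~$\gamma_0$ and becomes torsion, while $T$ permutes the
primitive~$u_v$ freely. Proposition~\ref{classical}~(b) now gives the formula.
Near the cusp the exponents are non-negative by the definition of~$\cL$, and they
are not integers.

(c) By Proposition~\ref{classical} and the $q$-expansion principle for~$X(N)$,
the $u_v$ are a basis of~$\cW$ on the non-cuspidal part of~$X(N)$. This gives the
first claim. The second follows from the choice of the extension at the cusps.
\end{proof}

\section{Comparing weight one and level one in characteristic $31$}\label{compare}

In this section we show that $\cV$ has no cohomology in characteristic~$\ell$.
Let $\Fr$ be the $k$-linear endomorphism of~$X^\circ_k$ obtained from the
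$N$-th power Frobenius of~$X^\circ_{\FF_\ell}$. On the Tate curve it is
$q\mapsto q^N$, and $\Fr^*\omega=\omega^N$. In the next statement $v^a$ and
$\bar v^a$ are read in~$k$.

\begin{prop}\label{twist}
For each $a\ge1$ there are two morphisms
$\Fr^*(\omega\otimes\cW_k)\to\omega^{1+a}$ on~$X^\circ_k$ which on the Tate curve
send the pullback of $\sum f_vu_v$ to
$$\sum_v v^af_v(q^N)\qquad\text{and}\qquad\sum_v\bar v^af_v(q^N),$$
respectively.
\end{prop}

\begin{proof}
We treat $v^a$. For $\bar v^a$ one replaces $i$ by~$-i$. It is enough to show
that $\sum_v v^a\,\Fr^*u_v$ is the expansion of a section of
$\omega^{1+a-N}\otimes\Fr^*\cW_k$ on all of~$X_k^\circ$, including the
supersingular points. Indeed, pairing with this section as in
Lemma~\ref{maps}~(b) gives $\delta^a$ times the desired morphism.

Let $A'=(E\smallsetminus E[N])^2\subset A$. A section of~$\omega^w$ on~$A'$ will be
called a function of weight~$w$. The $q$-expansion principle applies to such
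functions as well, with expansions in~$q$ whose coefficients are rational in
$e(z_1)$ and~$e(z_2)$. Raising to the $N$-th power defines a map
$\Fr^*\mathrm{pr}_*\cO(ND)\to\mathrm{pr}_*\cO_{A'}$ over~$X^\circ_k$. It is
pullback by the relative Frobenius of~$A$, so it is injective on every fibre and
its cokernel is torsion-free. Hence a section of the target belongs to the source
as soon as it does so on the Tate curve. We are reduced to finding a function of
weight $1+a-N^2$ on~$A'_k$ with expansion $\sum_v v^au_v^N$.

Let $\partial=(2\pi i)^{-1}(\partial/\partial z_1+i\,\partial/\partial z_2)$. This
is an invariant derivation on~$A$ over $\ZZ[1/6,i]$, and it raises weights by one.
Modulo~$\ell$ we have
$$\theta_{N,c}(\tau,z)^N\equiv\sum_{r\equiv c \bmod N}(-1)^{r-1/2}\,e(r^2\tau/2+rNz).$$
Therefore
\begin{equation}\label{bell}
\sum_v v^au_v^N\equiv\frac{(\partial^a\Theta)(Nz)}{\Theta(z)^{N^2}}
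=R(z)\cdot P_a\big(h(Nz),(\partial h)(Nz),\dots,(\partial^{a-1}h)(Nz)\big).
\end{equation}
Here $R(z)=\Theta(Nz)/\Theta(z)^{N^2}$ and $h=\partial\Theta/\Theta$. The
polynomial~$P_a$ has integer coefficients, and is homogeneous of degree~$a$ if
its $j$-th variable has degree~$j$. We examine the terms on the right.

Up to sign, $R$ is $\Delta^{(1-N^2)/4}$ times the product of the $N$-division
polynomials of the two factors. So it is a nowhere vanishing function of weight
$1-N^2$ on~$A'$.

Let $x=(2\pi i)^{-2}\wp$ be the Weierstrass coordinate. The second logarithmic
derivative of~$\vartheta$ with respect to $2\pi iz$ is $-x$ plus a term depending
only on~$\tau$. Since $i^2=-1$, that term cancels in
$$\partial h=x(z_2)-x(z_1).$$
Thus $(\partial^jh)(Nz)$ is a function of weight $j+1$ on~$A'$ for every
$j\ge1$.

Finally, $\partial R/R=Nh(Nz)-N^2h(z)$ is a function of weight one on~$A'$ whose
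expansion is divisible by~$N$. By the $q$-expansion principle,
$N^{-1}\partial R/R$ is again such a function. Modulo~$\ell$ its expansion
is~$h(Nz)$. So the right hand side of~\eqref{bell} is the expansion of a function
of weight $1+a-N^2$ on~$A'_k$.
\end{proof}

\begin{thm}\label{vanish}
We have $H^0(X,\cV/\fL_j\cV)=0$ for all~$j$.
\end{thm}

\begin{proof}
Identify $B/\fL_j$ with~$k$. Then $\chi$ reduces to $\gamma\mapsto\gamma^a$ for an
odd~$a$. Of the two identifications we take the one with $1\le a\le 15$. Note that
$\gamma^a=\bar\gamma^{32-a}$ in~$k$. With the notation of
Proposition~\ref{propV}~(b) we find
$$\sum_v v^af_v(q^N)=\sum_b v_b^aF_b(q^N),\qquad
\sum_v\bar v^{32-a}f_v(q^N)=\sum_b\bar v_b^{32-a}F_b(q^N).$$
Consequently, the two corresponding morphisms of Proposition~\ref{twist} factor
through the quotient bundle $\Fr^*(\cV/\fL_j\cV)$.

Suppose that $\cV/\fL_j\cV$ has a non-zero section, with expansion $(F_b)$. Then
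$$g=\sum_b v_b^aF_b(q^N)\qquad\text{and}\qquad g'=\sum_b\bar v_b^{32-a}F_b(q^N)$$
are cusp forms of level one over~$k$, of weights $1+a$ and $33-a$. The exponents
in $F_b(q^N)$ are congruent to~$b$ modulo~$N$, so neither form is zero. In~$k$ we
have $\bar v_b^{32-a}=v_b^a\,(v_b\bar v_b)^{1-a}=v_b^a\,(-2b)^{1-a}$. Hence the Fourier
coefficients satisfy
$$c_m(g')=(-2m)^{1-a}c_m(g)\qquad\text{for }\ell\nmid m.$$
Since $g\ne0$ has weight at most~$16$, either $a=11$ or $a=15$. The spaces of
cusp forms of weights $12$, $22$, $16$ and $18$ are spanned by $\Delta$,
$\Delta E_4E_6$, $\Delta E_4$ and $\Delta E_6$. For these forms $c_2/c_1$ equals
$-24$, $-288$, $216$ and~$-528$. As $2^5\equiv1 \bmod 31$, the case $a=11$ would
give $-288\equiv-24$ and the case $a=15$ would give $-528\equiv2\cdot216$
modulo~$31$. Both congruences are false.
\end{proof}

\begin{rem}
The weights $1+a$ and $33-a$ are those of the two low points of a non-ordinary
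theta cycle (see~\cite{Edi92}, Section~3). In effect, the end of the proof checks
that the eigenforms of level one and weights $12$ and $16$ are ordinary at~$31$.
\end{rem}

\begin{cor}\label{finite}
We have $H^0(X,\cV)=0$, and $H^1(X,\cV)$ is finite of order prime to~$\ell$. A
maximal ideal~$\fP$ of~$B$ lies in the support of $H^1(X,\cV)$ if and only if
$H^0(X,\cV/\fP\cV)\ne0$.
\end{cor}

\begin{proof}
The sheaf $\cV$ is flat over the Dedekind ring~$B$, so there are exact sequences
$$0\to H^0(X,\cV)/\fP\to H^0(X,\cV/\fP\cV)\to
\mathrm{Tor}_1^B\big(H^1(X,\cV),B/\fP\big)\to0 .$$
The module $H^0(X,\cV)$ is finitely generated and torsion-free, so
Theorem~\ref{vanish} shows that it is zero. By Lemma~\ref{maps}~(b), the dual
of~$\Sigma_{\chi,\CC}$ is $\Sigma_{\chi^{-1},\CC}$. This is the representation
obtained from the complex conjugate embedding of~$B$. Moreover,
$H^1(X(N)_\CC,\omega)$ is dual to the space of cusp forms of weight~$1$. By
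Proposition~\ref{propV}~(c), the vanishing of $H^0(X,\cV)$ therefore implies
$H^1(X,\cV)\otimes_B\CC=0$. The remaining assertions follow from the exact
sequences.
\end{proof}

\section{The ideal class of the cohomology}\label{class}

Let $\cl$ be the additive function from finitely generated $B$-modules to
$\Pic(B)$ with $\cl(B)=0$ and $\cl(B/\fP)=[\fP]$. Proposition~\ref{phi} in the
appendix provides a homomorphism $\varphi:\Pic(B)\to\FF_\ell$. In this section we
use only that
\begin{equation}\label{equiv}
\varphi\circ\sigma_j=\psi(j)\,\varphi .
\end{equation}

\begin{thm}\label{thmclass}
In $\FF_\ell$ we have
$$\sum_{\fP}\length_{B_\fP}\big(H^1(X,\cV)_\fP\big)\cdot\varphi(\fP)=-\varphi(\fL).$$
\end{thm}

The proof takes place on the quotient stack $\cY=[Y_{B_0}/\mu]$. Let
$\iota:S\to\cY$ be the reduced closed substack of supersingular points in
characteristic~$\ell$, and let $U$ be its complement. We write $G(\cY)$ for the
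Grothendieck group of coherent sheaves tensored with $\ZZ[1/2]$, and similarly
for $S$ and~$U$. These groups are modules over the representation ring
$\ZZ[1/2][\xi]/(\xi^{32}-1)$ of~$\mu$. This ring contains the idempotent
$$\mathbf e=\tfrac18\textstyle\sum_{m=0}^7(-\xi^4)^m,$$
whose character is the indicator function of the elements of order~$8$.

\begin{lem}\label{conc}
We have $\mathbf e\,G(\cY)=\iota_*\big(\mathbf e\,G(S)\big)$.
\end{lem}

\begin{proof}
Suppose that $t\in\mu$ fixes a geometric point of~$Y$ lying above~$U$. If the
point is not a cusp and its characteristic is not~$\ell$, then $t$ is induced by
an automorphism of an elliptic curve. The order of such an automorphism divides
$4$ or~$6$, so $t^4=1$. In the other cases $t$ preserves a line
in~$\Lambda/\ell$. For an ordinary point in characteristic~$\ell$, this line is
the kernel of the Drinfeld basis. For a cusp, it is the inverse image of the
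subgroup~$\mu_\ell$ of the Tate curve (\cite{KM}, Theorem~10.9.1). Then $t$ lies
in $\mu\cap\FF_\ell=\{\pm1\}$.

So $\xi^4$ is trivial on all stabilisers of~$U$. Since $U$ is tame, the line
bundle~$\xi^4$ comes from its coarse space (\cite{Alp}, Theorem~10.3). It is then
trivial near the generic points of the support of any coherent sheaf~$\cG$
on~$U$. By the localisation sequence, $(\xi^4-1)[\cG]$ is a combination of
sheaves with support of smaller dimension. Hence $(\xi^4-1)^3$
annihilates~$G(U)$. As $(\xi^4-1)\mathbf e=-2\mathbf e$, we get
$\mathbf e\,G(U)=0$. The lemma follows from the exact sequence
$G(S)\to G(\cY)\to G(U)$.
\end{proof}

A supersingular curve~$E_0$ over~$\Fbar_\ell$ has just one Drinfeld basis, the
zero map. So the geometric points of~$S$ above~$\fL_j$ correspond to the
curves~$E_0$, and their stabilisers are the groups $\mu\times\Aut(E_0)$. In
characteristic~$31$ there are three such curves. Two have automorphism
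group~$\{\pm1\}$, and the one with $j$-invariant $1728$ has a cyclic group of
order~$4$. We form Brauer characters by lifting roots of unity from $B/\fL_j$
to~$B$. An automorphism of~$E_0$ is identified with the lift~$\alpha$ of its
eigenvalue on~$\omega$.

\begin{lem}\label{local}
Consider a geometric point of~$S$ above~$\fL_j$ and an element $(t,\alpha)$ of its
stabiliser with $t$ of order~$8$.
\begin{enumerate}[(a)]
\item The eigenvalues of $(t,\alpha)$ on the conormal space of~$S$ lift to
$\alpha\,\xi(t)^j$ and $\alpha\,\xi(t)^{-j}$.
\item The Brauer character of the fibre of~$\cF$ takes the value~$\alpha$
at~$(t,\alpha)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The coordinates in the formal group of the two points of the universal
Drinfeld basis are a regular system of parameters (\cite{KM}, Section~5.4). The
formal group law is additive to first order, and $B_0$ is unramified at~$\ell$.
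So the conormal space is $\omega\otimes_{\FF_\ell}\Lambda/\ell$. The two
characters of~$\mu$ in $\Lambda/\ell$ are the reductions of $\xi^{\pm1}$
modulo~$\fL$, and thus those of $\xi^{\pm j}$ modulo~$\fL_j$.

(b) The point lies on the zero section of~$Z$. By Proposition~\ref{free}, the
fibre of~$\cF$ is therefore that of $\omega\otimes\cW_M$ at~$E_0$, where
$M=\ell^m$ and $m=n-2$. We must show that the Brauer character of~$\cW_M$ takes
the value~$1$. The curve~$E_0$ lifts to characteristic zero with its
automorphisms, so we can compute a trace over~$\CC$, using~\eqref{weil}.

For $\alpha=\pm1$ the operator is $u_v\mapsto u_{\pm tv}$. Its trace is~$1$
because $\pm t-1$ is a unit. If $\alpha$ has order~$4$, we take $\tau=i$, and the
trace is
$$\frac{(-1)^m}{M}\sum_{v\in\Lambda/M}e_M\big(\pm\mathrm{Re}(t)\,|v|^2\big).$$
Here $\mathrm{Re}(t)$ is a unit, since $(t+\bar t)^2=2$. The sum is the square of
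a quadratic Gauss sum and equals $(-1)^mM$. So the trace is again~$1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmclass}]
The sheaf $\cF$ is a vector bundle on~$\cY$ with an action of~$B$. We can thus
define a homomorphism $\Phi:G(\cY)\to\FF_\ell$ by
$$\Phi(\cG)=\varphi\big(\cl H^0(\cY,\cG\otimes\cF)\big)
-\varphi\big(\cl H^1(\cY,\cG\otimes\cF)\big).$$
By Corollary~\ref{finite}, the theorem amounts to $\Phi(\xi^{-1})=\varphi(\fL)$.

The bundle $\omega\otimes\cL$ and the action of~$T$ are defined over $\ZZ[1/6]$.
So $\sigma_j$ maps the $\xi$-eigenspace in the cohomology of~$\cF$ semilinearly
onto the $\xi^j$-eigenspace. By~\eqref{equiv} we get
$\Phi(\xi^{-j})=\psi(j)\Phi(\xi^{-1})$, and therefore
\begin{equation}\label{sixteen}
\Phi(\Psi)=16\,\Phi(\xi^{-1}),\qquad\text{where }\
\Psi=\sum_{j\in(\ZZ/32)^\times}\psi(j)\,\xi^{-j}.
\end{equation}
For $t\in\mu$ of order~$8$ put $s(t)=\xi(t)+\xi(t)^{-1}$. Then
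$$s(t)^2=2,\qquad \xi(t)^j+\xi(t)^{-j}=\psi(j)s(t),\qquad \Psi(t)=8s(t).$$
Since $\psi(j+4)=-\psi(j)$, the character~$\Psi$ vanishes at all other elements
of~$\mu$. In other words, $\Psi=\mathbf e\Psi$.

By Lemma~\ref{conc} we can write $\Psi=\iota_*z$ with $z\in\mathbf e\,G(S)$. The
embedding~$\iota$ is regular of codimension two. Taking derived pullbacks and
using the Koszul complex, we find $\Psi=\lambda z$ in~$G(S)$, where $\lambda$ is
the alternating sum of the exterior powers of the conormal bundle. The Brauer
character of~$z$ vanishes at $(t,\alpha)$ unless $t$ has order~$8$. In that case,
at a point above~$\fL_j$, Lemma~\ref{local} shows that the Brauer character of
$z\cdot\iota^*\cF$ takes the value
$$\frac{\Psi(t)\,\alpha}{(1-\alpha\xi(t)^j)(1-\alpha\xi(t)^{-j})}
=\frac{8s(t)}{\alpha+\alpha^{-1}-s},\qquad\text{where } s=\psi(j)s(t).$$
The averages of $(\alpha+\alpha^{-1}-s)^{-1}$ over the groups of order $2$
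and~$4$ are
$$\frac12\Big(\frac1{2-s}-\frac1{2+s}\Big)=\frac s2\qquad\text{and}\qquad
\frac14\Big(\frac1{2-s}-\frac1{2+s}-\frac2s\Big)=0 .$$
So the three supersingular curves together contribute~$s$. It follows that the
sections of $z\cdot\iota^*\cF$ above~$\fL_j$ have virtual dimension
$$\frac1{32}\sum_{t\text{ of order }8}8s(t)\cdot\psi(j)s(t)=2\psi(j)$$
over the residue field of~$B_0$ at~$\fL_j$. The ring~$B$ is totally ramified
over~$B_0$ at this prime, so this dimension is also the length over~$B$. Hence
$$\Phi(\Psi)=\sum_{j\in(\ZZ/32)^\times/\pm1}2\psi(j)\,\varphi(\fL_j)=16\,\varphi(\fL).$$
Comparing with~\eqref{sixteen} finishes the proof.
\end{proof}

\section{Application to Galois representations}\label{conclude}

We first show that every prime in the support of $H^1(X,\cV)$ gives a
representation with large image.

\begin{prop}\label{large}
Assume Situation~\ref{sit}. Let $\fP$ be a prime of~$B$ above $p\ne\ell$ with
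$H^0(X,\cV/\fP\cV)\ne0$. Then there is a cuspidal Katz eigenform of weight~$1$ on
$\Gamma_1(N^2)$ over~$\Fbar_p$ whose Galois representation~$\rho$ has the
following properties.
\begin{enumerate}[(a)]
\item It is unramified outside~$\ell$, and its conductor is~$N^2$.
\item Its restriction to a decomposition group at~$\ell$ is induced from a
character~$\eta$ of the unramified quadratic extension of~$\QQ_\ell$. The
quotient of~$\eta$ by its conjugate~$\eta'$ is wildly ramified.
\item Its image is large.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{propV}, a non-zero section gives Katz forms~$F_b$ of
weight~$1$ on~$\Gamma(N)$ over~$\Fbar_p$. They are not all zero, and they span a
representation of $\SL_2(\ZZ/N)$. They all vanish at the cusp~$\infty$, and hence
at every cusp.

The group $K=\Gamma(N/\ell)/\Gamma(N)$ consists of the matrices $1+(N/\ell)C$
with $C$ of trace zero over~$\FF_\ell$. Its characters are the maps
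$C\mapsto e_\ell(\Tr\beta C)$ with $\beta$ of trace zero. Call such a character
\emph{elliptic} if $\beta$ has no eigenvector over~$\FF_\ell$. Equivalently,
$\Tr\beta C\ne0$ for all nilpotent $C\ne0$. The matrix
$\left(\begin{smallmatrix}1&N/\ell\\0&1\end{smallmatrix}\right)$
multiplies~$F_b$ by $e_\ell(b)\ne1$. So none of its conjugates has a non-zero
fixed vector in the span of the~$F_b$, and only elliptic characters occur there.

Let $\epsilon$ be the sum of the idempotents of all elliptic characters. We
identify forms on~$\Gamma(N)$ with forms on $\Gamma_0(N^2)\cap\Gamma_1(N)$ by
$\tau\mapsto N\tau$. The element~$\epsilon$ is invariant under conjugation by
$\GL_2(\ZZ/N)$, so it commutes with the diamond operators and with the Hecke
operators at primes different from $\ell$ and~$p$. We can therefore choose a
cuspidal eigenform~$f$ of weight~$1$ for these operators with $\epsilon f=f$.

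Multiplication by the Hasse invariant places $f$ in weight~$p$, where all cusp
forms lift to characteristic zero. The lifting lemma of Deligne and Serre
(\cite{DS}, Lemme~6.11) gives a holomorphic eigenform~$g$ of weight~$p$ with
$\epsilon g=g$ whose eigenvalues reduce to those of~$f$. Let $\rho$ be the
semisimple mod~$p$ representation of~$g$. It is odd and unramified
outside~$\ell p$. Since it belongs to a Katz form of weight~$1$ and level prime
to~$p$, it is also unramified at~$p$ (\cite{CV},~\cite{Wie14}).

Consider the component at~$\ell$ of the automorphic representation of~$g$. It has
a vector on which $1+\ell^{n-1}M_2(\ZZ_\ell)$ acts through a character
$1+\ell^{n-1}C\mapsto e_\ell(\Tr\beta C)$, where $\beta\in M_2(\FF_\ell)$ has
irreducible characteristic polynomial. That is, it contains an unramified simple
stratum of level~$n-1$. Such a representation is supercuspidal. Its Langlands
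parameter is induced from a character of conductor~$\ell^n$ of the unramified
quadratic extension, and this character differs from its conjugate on the units
congruent to~$1$ modulo~$\ell^{n-1}$ (\cite{BH}, \S\S14, 19, 20 and~34). By
local-global compatibility~\cite{Car}, the $p$-adic representation of~$g$ has the
same shape at~$\ell$. Reduction modulo~$p$ is injective on roots of unity of
$\ell$-power order. This proves (a) and~(b).

By~(b), $\rho$ is irreducible and the order of its projective image is divisible
by~$31$. This excludes $A_4$, $S_4$ and~$A_5$. If the projective image were
dihedral, we would have $\rho\cong\rho\otimes\nu$ for a quadratic
character~$\nu$ unramified outside~$\ell$. Such a character is tamely ramified,
and not unramified, at~$\ell$. So $\eta/\eta'=\nu$ on inertia, which
contradicts~(b).
\end{proof}

\begin{thm}\label{mainthm}
For every $n\ge3$ there are a prime~$p$ with
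$$p^{30}\equiv1 \bmod 31^{n-1}$$
and a cuspidal Katz eigenform of weight~$1$ on $\Gamma_1(31^{2n})$
over~$\Fbar_p$ with the following properties. Its Galois representation is
unramified outside~$31$, has conductor~$31^{2n}$, and has projective image
$\PSL_2(\FF_{p^r})$ or $\PGL_2(\FF_{p^r})$ for some $r\ge1$. This representation
is not the reduction of any two-dimensional Artin representation.
\end{thm}

\begin{proof}
By Proposition~\ref{phi}~(b) we have $\varphi(\fL)\ne0$.
Theorem~\ref{thmclass} thus gives a prime~$\fP$ in the support of $H^1(X,\cV)$
with $\varphi(\fP)\ne0$. By Corollary~\ref{finite}, its residue
characteristic~$p$ is not~$\ell$ and $H^0(X,\cV/\fP\cV)\ne0$.
Proposition~\ref{phi}~(c) gives the congruence for~$p$, and
Proposition~\ref{large} gives the eigenform. The projective image is not
solvable and has order divisible by~$31$. It is therefore not a quotient of a
finite subgroup of $\PGL_2(\CC)$.
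\end{proof}

\begin{cor}\label{coreins}
For infinitely many primes~$p$ there is a Galois extension of~$\QQ$, ramified at
no finite prime other than~$31$, whose group is $\PSL_2(\FF_{p^r})$ or
$\PGL_2(\FF_{p^r})$ for some~$r$.
\end{cor}

\begin{proof}
The prime in Theorem~\ref{mainthm} satisfies $p>31^{(n-1)/30}$.
\end{proof}

Because the behaviour at~$31$ is known, the remaining ramification can be removed
in a single $\ZZ_{31}$-extension.

\begin{cor}\label{corzwei}
Let $L$ be the compositum of $\QQ(i,31^{1/32})$ with the anticyclotomic
$\ZZ_{31}$-extension of~$\QQ(i)$. Then $L$ has an everywhere unramified Galois
extension with group $\prod_{m\ge1}\PSL_2(\FF_{p_m^{r_m}})$, where the
primes~$p_m$ are distinct.
\end{cor}

\begin{proof}
Let $\rho$ be as in Proposition~\ref{large}. On inertia at~$\ell$, the associated
projective representation factors through~$\eta/\eta'$. This is a character of
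$\ZZ_\ell[i]^\times/\ZZ_\ell^\times\cong\ZZ/32\times\ZZ_\ell$. The anticyclotomic
extension absorbs the second factor, and $31^{1/32}$ absorbs the first by
Abhyankar's lemma. So the projective representation becomes unramified over~$L$.

Its image over~$L$ still contains $\PSL_2(\FF_{p^r})$, because $L$ lies in a
solvable extension of~$\QQ$. The image is not bigger, because $L$ contains
$\QQ(\sqrt{-31})$, the only quadratic field unramified outside~$31$. For distinct
large~$p$ these simple groups are not isomorphic, so the extensions are linearly
disjoint.
\end{proof}

The prime~$31$ is singled out by the congruence
$(1+\sqrt2)^{30}\equiv1 \bmod 31^2$, on which the appendix rests. The method does
not allow one to prescribe $p$ or~$r$. Nor does it say whether the Frobenius
at~$p$ is scalar. By~\cite{Wie07}, that is the condition which decides whether
these representations have multiplicity bigger than one.

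\appendix

\section{Appendix}\label{app}

We construct the character of the class group used above.

\begin{prop}\label{phi}
Assume Situation~\ref{sit}. There is a homomorphism
$\varphi:\Pic(B)\to\FF_\ell$ such that:
\begin{enumerate}[(a)]
\item $\varphi\circ\sigma_j=\psi(j)\,\varphi$ for all $j\in(\ZZ/32)^\times$;
\item $\varphi(\fL)\ne0$;
\item $\varphi(\fP)=0$ if $\fP$ lies above a prime $p\ne\ell$ with
$p^{30}\not\equiv1 \bmod \ell^{n-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
The field $F=\QQ(\sqrt2)$ has class number one and fundamental unit
$\varepsilon=1+\sqrt2$, of norm~$-1$. We have
$$\varepsilon^{15}=275807+195025\sqrt2,\qquad 275807=7\cdot31^2\cdot41 .$$
So $\varepsilon^{15}-\varepsilon^{-15}=2\cdot275807$, and
$\varepsilon^{30}\equiv1 \bmod 31^2$.

The element $\varpi=1+4\sqrt2$ has norm~$-31$. Hence $31$ is the product of the
primes $\fl=(\varpi)$ and $\fl'=(2-\varpi)$. For $x\in F^\times$ prime to~$\fl$
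put
$$\varphi_\fl(x)=\frac{x^{30}-1}{31} \bmod \fl\ \in\FF_{31}.$$
This is a homomorphism. It vanishes on the units and on the elements congruent
to~$1$ modulo~$\fl^2$. By class field theory it is a character of
$\Gal(\Qbar/F)$ unramified outside~$\fl$. Let $\varphi_{\fl'}$ be its conjugate
over~$\QQ$. The sum $\varphi_\fl+\varphi_{\fl'}$ sends an ideal of norm~$m$ prime
to~$31$ to $(m^{30}-1)/31$. It therefore factors through
$\Gal(F(\zeta_{31^2})/F)$.

Since $n\ge3$, the fraction field~$F'$ of~$B$ contains $F(\zeta_{31^2})$. So
$\varphi_\fl$ and $-\varphi_{\fl'}$ have the same restriction~$\varphi$ to
$\Gal(\Qbar/F')$. This restriction is unramified everywhere, and is thus a
character of the class group of~$F'$. It satisfies~(a), because
$\sigma_j(\sqrt2)=\psi(j)\sqrt2$.

Let $\fP$ be a prime of~$F'$ above a prime $(x)\ne\fl$ of~$F$, with residue
degree~$d$ over~$F$. Then
$$\varphi(\fP)=d\cdot\varphi_\fl(x).$$
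In the situation of~(c), the order of~$p$ modulo~$\ell^{n-1}$ is divisible
by~$\ell$. Hence so is~$d$, which proves~(c). This applies to $p=2$ and $p=3$,
because $2^5=1+31$ and $3^{15}\equiv-1+7\cdot31 \bmod 31^2$. Consequently
$\varphi$ factors through~$\Pic(B)$.

It remains to prove~(b). By~(a) it is enough to consider one prime above~$\fl'$,
and for such a prime $d=2$. Modulo~$\fl^2$ we have $\sqrt2\equiv116$, so
$\varpi\equiv15\cdot31$ and $2-\varpi\equiv2\,(1+8\cdot31)$. Thus
$$\varphi_\fl(2-\varpi)=6+30\cdot8=-2\ne0\quad\text{in }\FF_{31}.\qedhere$$
\end{proof}

\end{document}
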